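\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Var}{\operatorname{Var}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{open}[lemma]{Question}

\title{\bf A conformal view of the flip dynamics\\ on random planar triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the edge-flip Markov chain on triangulations of the sphere with $n$ vertices has relaxation time and mixing time at least of order $n^{3/2}/(\log n\log\log n)$. The earlier lower bound $n^{5/4}$, due to Budzinski, rests on graph distances. Our approach uses the conformal structure instead. We show that the total sensitivity of a cross-ratio to the edges of a uniform triangulation has mean $O(n^{-1/2})$, which is the order predicted by the KPZ relation. This estimate follows from Stokes' formula on the space of metric ribbon graphs, and requires no convergence to Liouville quantum gravity.
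\end{abstract}

\section{Introduction}

This work studies how fast a uniform random planar geometry can be renewed by local moves.

A planar map is a connected graph drawn on the sphere without crossings, up to orientation-preserving homeomorphism. It is a triangulation if its faces have three sides, and a quadrangulation if they have four. Large uniform maps of either kind are a basic model of two-dimensional quantum gravity \cite{ADJ97}, and their graph distances are now well understood. For instance, Curien, M\'enard and Miermont \cite{CMM13} built the uniform infinite quadrangulation from a labeled tree whose labels are distances seen from infinity. Le Gall \cite{LG13} and Miermont \cite{Mie13} proved that maps of size $n$, with distances divided by $n^{1/4}$, converge to the Brownian sphere.

Much less is known about the standard dynamics on these objects. To \emph{flip} an edge of a triangulation is to erase it and draw the other diagonal of the resulting quadrangle. Flipping uniformly chosen edges one after the other defines a Markov chain which has been used in simulations since the eighties \cite{KKM85}. The order of its mixing time is unknown. Budzinski \cite{Bud17} proved that it is at least $n^{5/4}$, using separating cycles of length $n^{1/4}$. For quadrangulations, Caraceni and Stauffer \cite{CS20} placed the relaxation time between $n^{5/4}$ and $n^{11/2}$, the lower bound coming from the radius of the map. To our knowledge the exponent $5/4$ has not been improved since. It has a simple meaning: after $n^{5/4}$ steps, each edge has been flipped a number of times comparable to the diameter. It is therefore natural to ask whether this many steps suffice.

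In the present work we show that they do not. For triangulations with $n$ vertices,
\[
t_{\rm rel}(n),\ t_{\rm mix}(n)\ \geq\ c\,\frac{n^{3/2}}{\log n\,\log\log n}\,, \tag{$*$}
\]
see Theorem \ref{main}. This holds for unlabeled and unrooted triangulations, so it is not caused by the slow motion of a tagged vertex.

Let us describe the slow observable. We give independent exponential lengths to the edges of the dual map and glue a half-infinite cylinder into each of its faces. This is Strebel's construction. It produces a Riemann sphere with one marked point for each vertex of the triangulation, and it varies continuously when a length passes through zero and the edge is flipped. Let $\lambda$ be the cross-ratio of four marked points. Up to logarithms, the sum over all edges of the squared derivatives of $\lambda$ is bounded by the Poisson bracket of $\log|\lambda|$ and $\arg\lambda$ for Kontsevich's Poisson structure \cite{Kon92}. A bracket is a divergence, so its mean is a boundary term. This term counts the necks, made of two triangles, that split the four points into two pairs, and the expected number of such necks is $O(n^{-1/2})$. This gives Theorem \ref{energy}.

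To obtain $(*)$ we must also show that a symmetric statistic of the cross-ratios has macroscopic fluctuations. We do this by peeling the triangulation along a Brownian motion, which finds annuli of definite modulus without any crossing estimate (Proposition \ref{tripod}).

Several ingredients come from earlier work. The link between Kontsevich's structure and periods on a double cover, which underlies Proposition \ref{bilinear}, is developed in \cite{BK20}; see \cite{ABC20} for the associated twist flows. Bounding an eigenvalue by the degree of a holomorphic map is an idea of Hersch \cite{Her70}, extended to K\"ahler manifolds in \cite{BLY94}. Peeling along a random walk was introduced in \cite{BC13}, and peeling was applied to conformal structures in \cite{Cur15}. Convergence of uniformized maps to Liouville quantum gravity has recently been obtained for other models \cite{HY26,OAI26}. We do not use these results.

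We prove only a lower bound, and only for triangulations. We expect the exponent $3/2$ to be sharp, see Question \ref{question}.

\medskip
The paper has the following plan. Section \ref{sec:def} introduces the dynamics and the Strebel surface, and states the two theorems. Section \ref{sec:var} studies the variation of a cross-ratio on a fixed triangulation. Theorem \ref{energy} is proved in Section \ref{sec:energy}. Section \ref{sec:annuli} constructs macroscopic annuli, and Section \ref{sec:end} completes the proof of Theorem \ref{main}.

\section{The flip dynamics and the Strebel surface}\label{sec:def}

Unless stated otherwise, $c$ and $C$ are positive constants that may change from line to line and do not depend on $n$, on the triangulation or on the edge lengths.

\subsection{Triangulations}

Loops and multiple edges are allowed. For $n\geq4$, let $\TT_n$ be the set of triangulations of the sphere with vertices labeled $1,\dots,n$. They have $3n-6$ edges and no nontrivial automorphism. Let $T_n$ be uniform in $\TT_n$. Once the labels are forgotten, it has the law of a uniform rooted triangulation whose root is forgotten.

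Let $Z(m_1,\dots,m_r;j)$ be the number of triangulations of the sphere with $j$ inner vertices and $r$ numbered holes, where the holes are bounded by vertex-disjoint simple cycles of lengths $m_1,\dots,m_r$, each carrying a root edge.

\begin{thm}[\cite{Kri07}]
Set $m=m_1+\dots+m_r$ and $k=j+r-1$. If $k\geq1$, then
\[
Z(m_1,\dots,m_r;j)=\frac{4^{k-1}(2m+3k-5)!!}{j!\,(2m+k-1)!!}\prod_{i=1}^r m_i\binom{2m_i}{m_i}.
\]
\end{thm}

We write $\varrho=12\sqrt3$ and $\beta(m)=3^m m\binom{2m}{m}$.

\begin{lemma}\label{count}
There are constants $c_0,C_0>0$ such that, for $j\geq2$,
\begin{align*}
Z(m;j)&\leq C\varrho^j j^{-5/2}\,\beta(m)\,e^{-c_0m^2/n} &&\text{if } j,m\leq n,\\
Z(m_1,\dots,m_r;j)&\geq c\,\varrho^j j^{r-7/2}\prod_{i=1}^r\beta(m_i)\,e^{-C_0m_i^2/j} &&\text{if } r\in\{1,3\}.
\end{align*}
\end{lemma}

\begin{proof}
Let $R(m,k)=4^{k-1}(2m+3k-5)!!/(k!\,(2m+k-1)!!)$ for $k\geq2$. Stirling's formula gives $R(0,k)\asymp\varrho^kk^{-5/2}$, and
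\[
\frac{R(i+1,k)}{3R(i,k)}=1-\frac{4i+6}{3(2i+k+1)}\in[1/3,1).
\]
This ratio is at least $e^{-C(i+1)/k}$. It is at most $e^{-c(i+1)/n}$ when $i,k\leq n$. Multiply over $0\leq i<m$ and use $k!/j!\asymp j^{r-1}$.
\end{proof}

Doubling the root edge and inserting a loop turns a rooted triangulation of the sphere into a triangulation of the $1$-gon, bijectively. Hence $\#\TT_n=n!\,Z(1;n-1)/(6n-12)$. For fixed $s\geq3$, the number of triangulations with $n$ vertices, $s$ of which are marked and ordered, is therefore
\begin{equation}\label{marked}
\#\TT_n/(n-s)!\ \asymp\ \varrho^n n^{s-7/2}.
\end{equation}

Let $\Delta$ denote the maximal degree, loops being counted twice. We use two known facts. First, the degree of the root vertex of a critical Boltzmann triangulation of the $1$-gon has an exponential tail \cite{CLG19}. Conditioning on the size and taking a union bound cost only polynomial factors. Second, $n^{-1/4}\operatorname{diam}(T_n)$ is tight \cite{LG13}. So there is a constant $A$ such that, as $n\to\infty$,
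\begin{equation}\label{known}
\P\big(\Delta(T_n)>A\log n\big)=O(n^{-3}),\qquad \P\big(\operatorname{diam}(T_n)>n^{0.26}\big)\to0 .
\end{equation}

\subsection{Flips}

An edge $e$ of $t\in\TT_n$ is \emph{flippable} if its two sides belong to different triangles. We then write $t^e$ for the flipped triangulation and still call the new edge $e$. Otherwise $e$ ends at a vertex of degree one, and we set $t^e=t$. The map $(t,e)\mapsto(t^e,e)$ is an involution. The chain that moves from $t$ to $t^e$, with $e$ uniform, is thus reversible for the uniform law. Its Dirichlet form is
\[
\mathcal{E}(f)=\frac1{2(3n-6)}\,\E\Big[\sum_e\big(f(T_n)-f(T_n^e)\big)^2\Big].
\]

The chain commutes with relabeling, so it projects to a reversible chain on unlabeled triangulations. The relaxation time $t_{\rm rel}(n)$ of the latter is the supremum of $\Var f(T_n)/\mathcal{E}(f)$ over nonconstant functions $f$ that are invariant under relabeling. Its total variation mixing time, with threshold $1/4$, satisfies $t_{\rm mix}(n)\geq(t_{\rm rel}(n)-1)\log2$, see \cite[Chapter 12]{LP17}. Lower bounds on $t_{\rm mix}(n)$ also hold for the rooted and the labeled chains, since both project to this one.

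\subsection{The Strebel surface}

The dual $t^*$ of $t\in\TT_n$ is a cubic map. We call its vertices \emph{nodes} and identify its edges with those of $t$. An edge is flippable if and only if it is not a loop of $t^*$.

Give each edge a length $\ell_e>0$. The face of $t^*$ dual to a vertex $v$ then has a perimeter $L_v$, and we set $L_*=\max_vL_v$. Glue into this face the flat cylinder $C_v=(\mathbb{R}/L_v\mathbb{Z})\times[0,\infty)$, and add a point $z_v$ at its infinite end. The result is a Riemann sphere with $n$ distinct marked points.

Away from the nodes and the marked points there are flat coordinates $\zeta=x+iy$, in which $t^*$ is horizontal. They are unique up to $\zeta\mapsto\pm\zeta+\mathrm{const}$. The nodes have cone angle $3\pi$. The \emph{cell} $D_v$ consists of $z_v$ and the interior of $C_v$, and $e^{2\pi i\zeta/L_v}$ maps it conformally onto the unit disk. Cutting along the vertical half-lines issued from the nodes divides the surface into strips $R_e\simeq[0,\ell_e]\times\mathbb{R}$, one for each edge.

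The construction makes sense for graphs with nodes of higher degree, and the marked surface depends continuously on the metric graph \cite{Str84,Kon92,Mon09}. We need the following case.

\begin{quote}
(C) If $e$ is flippable, the configuration $(z_v)$, modulo M\"obius maps, extends continuously to the wall $\{\ell_e=0,\ \ell_{e'}>0\text{ for }e'\neq e\}$. The extensions for $t$ and $t^e$ coincide on this wall.
\end{quote}

For four distinct vertices, put
\[
\lambda(a,b,c,d)=\frac{(z_a-z_b)(z_c-z_d)}{(z_a-z_c)(z_b-z_d)}=\frac1{\lambda(a,c,b,d)}.
\]
We normalize moduli so that $\{1<|z|<R\}$ has modulus $\frac1{2\pi}\log R$. By Teichm\"uller's theorem \cite[Chapter 4]{Ahl73}, if an annulus of modulus $\mu\geq1$ separates $\{z_a,z_b\}$ from $\{z_c,z_d\}$, then
\begin{equation}\label{teich}
|\lambda(a,b,c,d)|\leq32e^{-2\pi\mu}\leq e^{-1}.
\end{equation}
This holds for any four distinct points of the sphere.

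From now on $T_n$ is equipped with independent exponential lengths of mean one.

\subsection{The main result}

\begin{theorem}\label{main}
For all large $n$ there is a function $f_n:\TT_n\to[0,1]$, invariant under relabeling, such that
\[
\Var f_n(T_n)\geq c\qquad\text{and}\qquad\mathcal{E}(f_n)\leq Cn^{-3/2}\log n\,\log\log n .
\]
In particular $(*)$ holds.
\end{theorem}

The bound on $\mathcal{E}(f_n)$ comes from an estimate on the conformal structure. Choose the coordinate $z$ for which $z_1=0$, $z_3=1$ and $z_4=\infty$. Then $z_2=\lambda:=\lambda(1,2,3,4)$, and we write $\log\lambda=u+i\theta$. Let
\[
\omega=\frac{\d z}{z},\qquad\omega'=\frac{(\lambda-1)\,\d z}{(z-\lambda)(z-1)},\qquad\omega\omega'=Q\,\d\zeta^2 .
\]
The function $Q$ does not depend on the flat coordinate. It is $O(r^{-2/3})$ at flat distance $r$ from a node. In $D_v$ it is a holomorphic function of $e^{2\pi i\zeta/L_v}$ that vanishes at $0$, because $\omega\omega'$ has only simple poles. The \emph{energy} of the four points is
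\[
\Gamma=\sum_v\Gamma_v,\qquad\Gamma_v=\int_{C_v}|Q|^2\,\d x\,\d y .
\]

\begin{theorem}\label{energy}
For every $n\geq4$ and every $a\in\mathbb{R}$,
\[
\E\big[\Gamma\,\ind_{\{a\leq u\leq a+1\}}\big]\leq Cn^{-1/2}.
\]
\end{theorem}

Here is a heuristic reading of the exponent, which plays no role in the proofs. On a piece of surface of flat size one, $|Q|$ is comparable to the area of that piece in the coordinate $z$. So $\Gamma$ behaves like the sum of the squared areas of the triangles. The KPZ relation for pure gravity \cite{DS11} reads $\mathsf{x}=\frac23\delta^2+\frac13\delta$. A squared area has $\mathsf{x}=2$, which gives $\delta=3/2$ and predicts $\Gamma\approx n^{1-\delta}=n^{-1/2}$.

\section{The variation of a cross-ratio}\label{sec:var}

In this section $t\in\TT_n$ is fixed, and $\partial_e$ stands for $\partial/\partial\ell_e$.

\subsection{Periods and the Poisson bracket}

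The \emph{period} of an edge is the integral
\[
p_e=\int_{\mathbb{R}}Q(x+iy)\,\d y
\]
along a vertical line of $R_e$. By Cauchy's theorem it does not depend on $x\in[0,\ell_e]$.

\begin{lemma}\label{deriv}
The cross-ratio is a smooth function of the lengths, and $\partial_e\log\lambda=-p_e/2\pi$.
\end{lemma}

\begin{proof}
A change of lengths is realized by stretching each strip horizontally. This map is quasiconformal, and its Beltrami coefficient depends smoothly on the lengths. By the Ahlfors--Bers theorem \cite[Chapter V]{Ahl06}, $\lambda$ is smooth, and an infinitesimal Beltrami coefficient $\nu$ changes it by
\[
-\frac1\pi\int\nu(z)\,\frac{\lambda(\lambda-1)}{z(z-1)(z-\lambda)}\,|\d z|^2 .
\]
So $\log\lambda$ changes by $-\frac1\pi\int\nu\,\omega\omega'$. For $\partial_e$, the coefficient in flat coordinates is $1/(2\ell_e)$ on $R_e$ and $0$ elsewhere.
\end{proof}

Each node has three \emph{corners}. We say that a corner is of type $(e,e')$ if it leads from $e$ to $e'$ clockwise around the node. Let $b_{ee'}$ be the number of corners of type $(e,e')$ minus the number of corners of type $(e',e)$. For functions of the lengths, define
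\[
\{F,G\}=\sum_{e,e'}b_{ee'}\,\partial_eF\,\partial_{e'}G .
\]
We record three elementary properties.
\begin{itemize}
\item We have $\sum_{e'}|b_{ee'}|\leq4$ for every $e$.
\item We have $\{L_v,\cdot\}=0$ for every $v$. Indeed, if $e'$ has endpoints $v_1,v_2$ in $t$, the two triangles along $e'$ contribute $\pm(\ind_{v=v_1}-\ind_{v=v_2})$ to the coefficient of $\partial_{e'}$, with opposite signs.
\item Flipping a flippable edge $e$ changes $b_{ee'}$ into $-b_{ee'}$ for every $e'$.
\end{itemize}

\begin{proposition}\label{bilinear}
We have $\Gamma=2\pi^2\{u,\theta\}$. In particular this bracket is nonnegative.
\end{proposition}

\begin{proof}
On $R_e$, let $F_e$ be the primitive of $Q$ that tends to $\pm ip_e/2$ as $y\to\pm\infty$. This normalization is compatible with turning the strip upside down, which changes $F_e$ into $-F_e$. By Stokes' formula,
\[
\int_{R_e}|Q|^2\,\d x\,\d y=\frac1{2i}\int_{\partial R_e}\overline{F_e}\,\d F_e .
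\]

Consider the half-line issued from a corner of type $(e,e')$, drawn pointing upwards. It has $R_e$ on its left and $R_{e'}$ on its right. Along it, $F_e-F_{e'}$ is the constant $i(p_e-p_{e'})/2$. If $h=\int_0^\infty Q\,\d y$ is the integral along this half-line, its two sides together contribute $-\frac i4(\bar p_e-\bar p_{e'})h$ to $\Gamma$.

Let $p_1,p_2,p_3$ be the periods around a node, in clockwise order. Each is the sum of the two adjacent half-line integrals. So the corner between the first two edges has $h=(p_1+p_2-p_3)/2$, and the node contributes
\[
-\frac i8\sum_{\rm cyclic}(\bar p_1-\bar p_2)(p_1+p_2-p_3)=\frac12\operatorname{Im}\big(\bar p_1p_2+\bar p_2p_3+\bar p_3p_1\big).
\]
By Lemma \ref{deriv}, $\operatorname{Im}(\bar p_ep_{e'})=4\pi^2(\partial_eu\,\partial_{e'}\theta-\partial_{e'}u\,\partial_e\theta)$. It remains to sum over the nodes.
\end{proof}

\subsection{Two bounds on periods}

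The first bound compares the gradient of $\log\lambda$ with the energy. If $e$ has endpoints $v,v'$ in $t$, let
\[
W_e=\log\big(2+(L_v+L_{v'})/\ell_e\big).
\]

\begin{lemma}\label{trace}
We have $\sum_e|p_e|^2/W_e\leq C\Delta(t)\,\Gamma$.
\end{lemma}

\begin{proof}
On $C_v$, expand $Q=\sum_{k\geq1}a_ke^{2\pi ik\zeta/L_v}$. Then $\Gamma_v=\frac{L_v^2}{4\pi}\sum_k|a_k|^2/k$. Average the vertical integrals of $Q$ over a half of $R_e$ lying in $C_v$. The result is
\[
\sum_{k\geq1}\frac{L_va_k}{2\pi k}\,\kappa_k,\qquad\text{where }|\kappa_k|\leq\min\Big(1,\frac{L_v}{\pi k\ell_e}\Big).
\]
By Cauchy--Schwarz, its squared modulus is at most $C\Gamma_v\sum_k|\kappa_k|^2/k\leq C\Gamma_vW_e$. Hence $|p_e|^2\leq CW_e(\Gamma_v+\Gamma_{v'})$, and we sum over $e$.
\end{proof}

The second bound concerns short edges. A \emph{neck} is a cycle of two edges in $t^*$ that does not bound a cell. Equivalently, the third edges at its two nodes lie on opposite sides of it. A neck is \emph{splitting} if it separates $z_1$ from $z_4$ and also separates $z_2$ from $z_3$.

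\begin{lemma}\label{koebe}
{\rm(i)} For every edge, $|p_e|\leq C/\ell_e$.

{\rm(ii)} Let $J\ni e$ be a subgraph of $t^*$ which is either a tree with at most two edges or a non-splitting neck. Let $|J|$ be its total length, and suppose that all edges outside $J$ have length at least $s$. Then
\[
|p_e|\leq C\ell_e^{-1}\big(|J|/s\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\xi\in C_v$ be the point at height $y$ on the middle vertical line of $R_e$, and put $r=\max(\ell_e,|y|)$.

Suppose first that $|y|\leq L_v$. The open flat disk $B$ of center $\xi$ and radius $r/2$ is then embedded in the sphere and contains no marked point. Indeed it lies in $R_e$ if $|y|\leq\ell_e$, and in $C_v$ otherwise. Each of $\omega,\omega'$ has the form $\d\varphi/\varphi$, where $\varphi$ is a M\"obius function of $z$ whose zero and pole are marked points. Koebe's one-quarter theorem in $B$ gives $|\varphi'/\varphi|\leq8/r$ at $\xi$. Therefore
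\begin{equation}\label{point}
|Q(\xi)|\leq C/r^2 .
\end{equation}
The same argument gives $|Q|\leq C/L_v^2$ on the whole circle at height $L_v$ in $C_v$. For $|y|\geq L_v$, Schwarz's lemma in $D_v$ then gives $|Q(\xi)|\leq CL_v^{-2}e^{-2\pi|y|/L_v}$. So \eqref{point} holds for every $y$, and (i) follows by integration.

For (ii), put $R=2\max(|J|,|y|)$. We claim that
\begin{equation}\label{gain}
|Q(\xi)|\leq Cr^{-2}(R/s)^{1/4}.
\end{equation}
By \eqref{point} we may assume $R\leq e^{-22}s/2$. The boundary of $D_v$ contains an edge outside $J$, so $|y|\leq s\leq L_v$ and the disk $B$ is available.

For a point at height $y'$ above $x'\in t^*$, let $d=\max(|y'|,\operatorname{dist}_{t^*}(x',J))$. This function is $1$-Lipschitz for the flat metric, and $d\leq R$ on $B$. For $\rho\leq s/2$, the set $\{d<\rho\}$ is a regular neighborhood of $J$. Its area is $2\rho|J|+2k\rho^2$, where $k\leq5$ is the number of half-edges leaving $J$. The set $\{R<d<s/2\}$ is one annulus if $J$ is a tree, and two annuli if $J$ is a neck. Testing extremal length with the metric $|\d\zeta|/d$ shows that each of them has modulus at least $\mu=\frac1{22}\log(s/2R)\geq1$.

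By the assumption on $J$, one of these annuli separates $B$ from both poles of $\omega$, or from both poles of $\omega'$. For the corresponding $\varphi$, inequality \eqref{teich} gives $|\varphi/\varphi(\xi)-1|\leq32e^{-2\pi\mu}$ on $B$. Cauchy's estimate then gives $|\varphi'/\varphi|\leq Ce^{-2\pi\mu}/r$ at $\xi$. Since $2\pi/22>1/4$, this proves \eqref{gain}. Finally $R\leq2|J|r/\ell_e$, and integrating \eqref{gain} in $y$ gives (ii).
\end{proof}

\section{The mean energy}\label{sec:energy}

Fix $n$ and $a$. Let $\chi:\mathbb{R}\to[0,1]$ be smooth and nondecreasing, with $\chi'\geq1/2$ on $[a,a+1]$. By Proposition \ref{bilinear}, it suffices to bound $\E[\chi'(u)\{u,\theta\}]$.

\subsection{Integration by parts}

Let $\sigma$ be the sum of the two smallest edge lengths. Fix a smooth nondecreasing function $\psi$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Write $L=(L_1,\dots,L_n)$.

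\begin{lemma}\label{stokes}
For every $\varepsilon>0$ and every smooth, compactly supported $\Psi:(0,\infty)^n\to[0,1]$,
\[
\E\big[\Psi(L)\,\psi(\sigma/\varepsilon)\,\chi'(u)\{u,\theta\}\big]=-\varepsilon^{-1}\,\E\big[\Psi(L)\,\psi'(\sigma/\varepsilon)\,\chi(u)\{\sigma,\theta\}\big].
\]
\end{lemma}

\begin{proof}
For fixed $t$, consider the vector field with components
\[
Y_e=\chi(u)\sum_{e'}b_{ee'}\,\partial_{e'}\theta .
\]
It is single-valued, although $\theta$ is not. Since $b$ is antisymmetric, $\operatorname{div}Y=\chi'(u)\{u,\theta\}$. Moreover $Y$ annihilates every function of $L$. This includes the density $\exp(-\sum_e\ell_e)=\exp(-\sum_vL_v/2)$ of the lengths.

Put $\Xi=\Psi(L)\psi(\sigma/\varepsilon)\exp(-\sum_e\ell_e)$, a Lipschitz function with bounded support. Apply the divergence theorem to $\Xi Y$ on $\{\ell_e\geq\delta\text{ for all }e\}$, with $\delta<\varepsilon/2$, and sum over $t$. Letting $\delta\to0$ gives the lemma, provided the sum over $(t,e)$ of the boundary terms
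\[
I_\delta(t,e)=\int_{\{\ell_e=\delta\}}\Xi\,Y_e
\]
tends to $0$.

If $e$ is not flippable, then $\ell_e=L_v$ for some $v$, and $I_\delta(t,e)=0$ for small $\delta$ because of $\Psi$.

Suppose that $e$ is flippable. On the support of the integrand, all other lengths are at least $\varepsilon/2$. Since $b_{ee}=0$, the component $Y_e$ involves only derivatives in these other lengths, and they are bounded by $C/\varepsilon$ by Lemmas \ref{deriv} and \ref{koebe}(i). By (C), $\lambda$ converges locally uniformly to its value on the wall as $\delta\to0$. The derivatives $\partial_{e'}\theta$, being bounded, therefore converge weakly-$*$ to the tangential derivatives on the wall. So $I_\delta(t,e)$ converges to the integral of $\Xi\,\chi(u)\sum_{e'}b_{ee'}\partial_{e'}\theta$ over the wall.

On the wall, the functions $\lambda$ and $\Xi$ are the same for $t$ and $t^e$, whereas the coefficients $b_{ee'}$ are opposite. The limits thus cancel under the involution $(t,e)\mapsto(t^e,e)$.
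\end{proof}

\subsection{The contribution of necks}

Let $\mathcal{N}$ be the number of splitting necks of $T_n^*$.

\begin{lemma}\label{flux}
We have
\[
\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\,\E\big[\ind_{\{\varepsilon\leq\sigma\leq2\varepsilon\}}\,|\{\sigma,\theta\}|\big]\leq C\,\E[\mathcal{N}].
\]
\end{lemma}

\begin{proof}
Since $n$ is fixed, we may fix $t$, and also the shortest edge $e$ and the second shortest edge $e'$. Let $s$ be the third smallest length. By Lemmas \ref{deriv} and \ref{koebe}(i),
\[
|\{\sigma,\theta\}|\leq C/s+C\,\ind_{\{b_{ee'}\neq0\}}\big(|p_e|+|p_{e'}|\big).
\]
The pair $(\ell_e,\ell_{e'})$ ranges over a set of area $O(\varepsilon^2)$, and $s\geq\varepsilon/2$. So the term $C/s$ contributes $O(\varepsilon\log(1/\varepsilon))$, with a constant depending on $n$, and disappears in the limit.

Suppose that $b_{ee'}\neq0$. Then $e$ and $e'$ share a node. Neither is a loop of $t^*$, and they do not bound a cell, since in these cases there would be exactly one corner of each of the types $(e,e')$ and $(e',e)$. Hence $J=\{e,e'\}$ is a tree or a neck.

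Write $(\ell_e,\ell_{e'})=(\varepsilon\alpha,\varepsilon\alpha')$. The remaining contribution is at most a constant times
\[
\int_{\{\alpha\leq\alpha',\ 1\leq\alpha+\alpha'\leq2\}}\E\big[\varepsilon(|p_e|+|p_{e'}|)\,\ind_{\{s\geq\varepsilon\alpha'\}}\big]\,\d\alpha\,\d\alpha',
\]
where the expectation is over the other lengths. Apply Lemma \ref{koebe}(ii) to the tree $\{e\}$ and Lemma \ref{koebe}(i) to $e'$. As $\alpha'\geq1/2$, this gives $\varepsilon(|p_e|+|p_{e'}|)\leq C\alpha^{-3/4}$. The integral is therefore bounded by an absolute constant.

If $J$ is not a splitting neck, Lemma \ref{koebe}(ii) also applies to $J$. It gives $\varepsilon(|p_e|+|p_{e'}|)\leq C\alpha^{-1}(\varepsilon/s)^{1/4}$, and the integral tends to $0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{necks}
We have $\E[\mathcal{N}]\leq Cn^{-1/2}$.
\end{lemma}

\begin{proof}
A neck is dual to two triangles that share two edges and whose third sides are loops. Removing them leaves two triangulations of the $1$-gon, which determine the original triangulation. Let $j$ be the number of vertices of the one containing vertex $1$. If the neck is splitting, this piece contains exactly one of the vertices $2,3$ and does not contain $4$. There are at most $2j^2(n-j)^2(n-4)!$ such labelings. By Lemma \ref{count} and \eqref{marked} with $s=4$,
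\[
\E[\mathcal{N}]\leq\frac{C}{n^{1/2}}\sum_{j=2}^{n-2}j^{-1/2}(n-j)^{-1/2}\leq Cn^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
The integrand on the left of Lemma \ref{stokes} is nonnegative. Let $\varepsilon\to0$ and then $\Psi\uparrow1$. Monotone convergence and Lemmas \ref{flux} and \ref{necks} give $\E[\chi'(u)\{u,\theta\}]\leq Cn^{-1/2}$, with $C$ independent of $a$.
\end{proof}

\section{Macroscopic annuli}\label{sec:annuli}

This section shows that the vertices have a positive chance of forming three conformally separated groups of any prescribed sizes.

\begin{proposition}\label{tripod}
Let $\tau_1,\tau_2,\tau_3>0$ have sum $1$, and let $\eta>0$. There is $c>0$, depending on these numbers, such that for all large $N$ the following holds with probability at least $c$. The vertex set of $T_N$ contains disjoint subsets $V_1,V_2,V_3,V_*$ such that
\begin{itemize}
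\item $|\#V_i-\tau_iN|\leq\eta N$ for $i=1,2,3$, and $\#V_*\leq\eta N$;
\item for $i=1,2,3$, an annulus of modulus greater than $1$ separates $\{z_v:v\in V_i\}$ from $\{z_v:v\notin V_i\cup V_*\}$.
\end{itemize}
\end{proposition}

We first find one annulus in $T_n$ by a local exploration. We then compare with a larger triangulation containing three such annuli.

\subsection{Cells are small}

We keep the coordinate in which $z_1=0$, $z_3=1$ and $z_4=\infty$. Let $g$ be the function $\log|z|$ truncated to $[-20,20]$. Let $\mathcal{G}$ be the event that $|z_2|\leq e^{-20}$, that $|z_5|\geq e^{20}$, and that $g$ has oscillation at most $1$ on every closed cell.

\begin{lemma}\label{small}
We have $\liminf_{n\to\infty}\P(\mathcal{G})>0$.
\end{lemma}

\begin{proof}
Put $\kappa=e^{-20}$. We first show that the conditions on $z_2$ and $z_5$ hold with probability bounded below. Take $K_0$ distinct points of the sphere, with $K_0$ a large constant, and send one of them to infinity. Let $d_0$ be the diameter of the others. By the pigeonhole principle, a large subset of them has diameter $d_1\leq\kappa d_0/2$. By the same principle, this subset contains two points $\xi,\xi'$ at distance at most $\kappa d_1/2$. It also contains a point $\xi_1$ at distance at least $d_1/2$ from $\xi$, and some finite point $\xi_0$ of the original set is at distance at least $d_0/2$ from $\xi$. Thus
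\[
|\xi'-\xi|\leq\kappa|\xi_1-\xi|\leq\kappa^2|\xi_0-\xi| .
\]
So $(\xi,\xi',\xi_1,\infty,\xi_0)$ is in the position required of $(z_1,\dots,z_5)$. Since the labels are exchangeable, the two conditions hold with probability at least $K_0^{-5}$.

It remains to show that they imply the oscillation bound outside an event of probability $o(1)$. By \eqref{known} we may assume that $\operatorname{diam}(T_n)\leq n^{0.26}$ and $L_*\leq\log^3n$.

Let $g_-$ be $\log|z|$ truncated to $[u,0]$. On $\{|\lambda|\leq|z|\leq1\}$ we have $|\omega'|\geq|\omega|/8$. Hence, in the flat metric, $\int|\nabla g_-|^4\leq64\Gamma$. Morrey's inequality on the square $[0,L_v]^2\subset C_v$ gives
\begin{equation}\label{morrey}
\operatorname{osc}_{\partial D_v}g_-\leq CL_v^{1/2}\,\Gamma^{1/4}.
\end{equation}

The cell $D_1$ contains $0$ but not $\lambda$, so its boundary has a point where $g_-=u$. Likewise $\partial D_3$ has a point where $g_-=0$. Summing \eqref{morrey} along a shortest path from $1$ to $3$ in $T_n$ gives $|u|\leq n^{0.27}\Gamma^{1/4}$ for large $n$. If $\Gamma\geq n^{-0.1}$, it follows that
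\[
\frac{\Gamma}{(1+|u|)^{5/4}}\geq c\,\Gamma^{11/16}\,n^{-0.3375}\geq c\,n^{-0.41}.
\]
The left-hand side has mean $O(n^{-1/2})$, by Theorem \ref{energy} summed over $a\in\mathbb{Z}$. So this case has probability $o(1)$. In the remaining case, \eqref{morrey} shows that $g_-$ has oscillation $o(1)$ on all cell boundaries.

The same argument, for the vertices $(4,5,3,1)$ and the coordinate $1/z$, treats $\log|z|$ truncated to $[0,\log|z_5|]$. Hence $g$ has oscillation $o(1)$ on all cell boundaries.

Finally, the extreme values of $g$ on a closed cell are attained on its boundary. This is the maximum principle, except for the minimum on $D_1$ and the maximum on $D_4$. For these two, the boundary already contains a point where $g=-20$, respectively $g=20$.
\end{proof}

\subsection{Peeling along a Brownian motion}

Consider a triangulation with edge lengths and three distinct vertices $x,y,w$. Run a Brownian motion on the Riemann sphere from $z_y$. Let $\{y\}=S_1\subset S_2\subset\cdots$ be the successive values of the set of vertices whose closed cells it has hit. Each $S_k$ is connected in the triangulation.

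Suppose that neither $x$ nor $w$ belongs to $S_k$ or is adjacent to it. Group the triangles with no vertex in $S_k$ into components, two triangles being connected when they share an edge. The component surrounding $x$ is called the \emph{hole} of $x$ at step $k$, and similarly for $w$. The complement of a hole is also connected in the dual. So a hole is bounded by a simple cycle.

Step $k$ is \emph{successful} if these two holes are defined and if an annulus of modulus greater than $1$ separates the closed cells of the vertices of one hole from those of the other. Boundary vertices are included here.

If some step is successful, we stop at the first one. The \emph{output} $\mathfrak{a}$ is the triangulation with the two holes removed. It is a triangulated cylinder with a marked inner vertex $y$ and two disjoint simple boundaries, of lengths $m$ on the side of $x$ and $m'$ on the side of $w$. It has no nontrivial automorphism, so we may fix once and for all a root edge on each boundary. Let $|\mathfrak{a}|$ be its number of vertices, boundaries included.

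\begin{lemma}\label{local}
Fill the two holes of such a cylinder $\mathfrak{a}$ with arbitrary triangulations having marked inner vertices $x$ and $w$. Given the lengths, the probability that the exploration outputs this copy of $\mathfrak{a}$ depends only on $\mathfrak{a}$ and on the lengths of its inner edges.
\end{lemma}

\begin{proof}
On this event, every $S_k$ up to the final step consists of inner vertices of $\mathfrak{a}$. The part of the surface covered by their cells is determined by $\mathfrak{a}$ and its inner lengths. By conformal invariance, so is the law of the sequence $(S_k)$ until it first contains a boundary vertex of $\mathfrak{a}$.

Until then, each filling is connected and is contained in the corresponding hole. The triangles and vertices of $\mathfrak{a}$ that belong to the holes at step $k$ thus do not depend on the fillings. Neither does the open region in which the separating annulus must lie. So the success of step $k$, and the output, do not depend on the fillings.
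\end{proof}

Let $\pi(\mathfrak{a})$ be this probability averaged over the lengths, and put
\[
\Sigma_n=\sum_{|\mathfrak{a}|\leq n}\pi(\mathfrak{a})\,\varrho^{-|\mathfrak{a}|}\,\beta(m)\beta(m')\,e^{-c_0(m^2+m'^2)/n}.
\]

\begin{lemma}\label{weight}
For all large $n$, we have $\Sigma_n\geq c\,n^{3/2}$.
\end{lemma}

\begin{proof}
Explore $T_n$ with $(x,y,w)=(1,3,4)$, and assume that $\mathcal{G}$ holds. With probability bounded below by an absolute constant, before leaving $\{|g|<8\}$, the Brownian motion makes a loop around $0$ in $\{-8<g<-7\}$ and another one in $\{7<g<8\}$.

Consider the time when both loops are complete. The visited cells lie in $\{|g|\leq9\}$, and their neighbors in $\{|g|\leq10\}$. The cells meeting the segment $[0,z_2]$ lie in $\{g\leq-19\}$ and form a connected set of vertices. Hence $1$ and $2$ are inner vertices of the same hole. So are $4$ and $5$.

The closed cells of the vertices of the first hole form a connected set that contains $0$ and avoids the Brownian path. They therefore lie in $\{g<-7\}$. Those of the second hole lie in $\{g>7\}$. The annulus in between has modulus $7/\pi>1$, so this step is successful. The exploration has stopped by then, and the holes at earlier steps are larger.

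By Lemma \ref{small}, there is thus a probability at least $c_1>0$ that the exploration succeeds, with $2$ inside the hole of $1$ and $5$ inside the hole of $4$.

The exploration does not use the labels $2$ and $5$. Given its result, each of them is uniform among the $n-3$ unmarked vertices. The probability that $2$ falls in the hole of $1$ while this hole has fewer than $\delta n$ inner vertices is therefore at most $2\delta$, and the same holds for $5$. Take $\delta=c_1/8$. With probability at least $c_1/2$, the exploration succeeds and both holes have at least $\delta n$ inner vertices.

By Lemma \ref{local} and \eqref{marked} with $s=3$, this probability is at most
\[
C\varrho^{-n}n^{1/2}\sum_{|\mathfrak{a}|\leq n}\pi(\mathfrak{a})\sum_{\substack{j+j'=n-|\mathfrak{a}|\\ j,j'\geq\delta n}}jZ(m;j)\,j'Z(m';j').
\]
By Lemma \ref{count}, the last expression is at most $Cn^{1/2}\cdot n\cdot n^{-3}\,\Sigma_n$.
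\end{proof}

\subsection{Proof of Proposition \ref{tripod}}

We may assume $\eta\leq\frac12\min_i\tau_i$. Let $n=\lfloor\varepsilon N\rfloor$, where $\varepsilon=\min(\eta/6,\,c_0\eta/C_0)$. In this proof the constants depend on $\eta$ and on the $\tau_i$.

Mark seven vertices $x_1,y_1,x_2,y_2,x_3,y_3,w$ of $T_N$. Run the three explorations associated with $(x_i,y_i,w)$, using independent Brownian motions. Consider the marked triangulations obtained by gluing the following pieces.
\begin{itemize}
\item Three cylinders $\mathfrak{a}_i$ with $|\mathfrak{a}_i|\leq n$, boundary lengths $m_i,m_i'$ and marked vertex $y_i$.
\item On the first boundary of $\mathfrak{a}_i$, a triangulated disk with $j_i$ inner vertices, one of which is $x_i$. We require $(\tau_i-\eta)N\leq j_i\leq(\tau_i-\eta/2)N$.
\item On the three second boundaries, a triangulation with three holes and $j_0=N-\sum_{i=1}^3(j_i+|\mathfrak{a}_i|)$ inner vertices, one of which is $w$.
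\end{itemize}
All of $j_0,\dots,j_3$ lie between $\eta N$ and $N$.

Given such a triangulation, the three explorations output these three cylinders with probability $\prod_i\pi(\mathfrak{a}_i)$. This follows from Lemma \ref{local}, since the cylinders have disjoint edge sets. On this event the conclusion of the proposition holds. Take for $V_i$ the inner vertices of the $i$-th disk, and for $V_*$ the vertices of the cylinders.

The marked triangulation and the outputs together determine all the pieces, so different choices give disjoint events. By \eqref{marked} with $s=7$, the probability of their union is at least
\[
c\,\varrho^{-N}N^{-7/2}\sum_{\mathfrak{a}_1,\mathfrak{a}_2,\mathfrak{a}_3}\ \sum_{j_1,j_2,j_3}j_0Z(m_1',m_2',m_3';j_0)\prod_{i=1}^3\pi(\mathfrak{a}_i)\,j_iZ(m_i;j_i).
\]
Our choice of $\varepsilon$ gives $C_0/j_i\leq c_0/n$ for $i=0,\dots,3$. By Lemmas \ref{count} and \ref{weight}, the last display is at least
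\[
c\,N^{-7/2}\cdot N^3\cdot N^{1/2}\cdot\big(N^{-3/2}\,\Sigma_n\big)^3\geq c>0 .
\]
This proves Proposition \ref{tripod}.\qed

\section{End of the proof of Theorem \ref{main}}\label{sec:end}

\subsection{The observable}

Let $h(u)=\min(1,\max(0,-u))$. Fix a large integer $K$, to be chosen in Section \ref{sec:variance}. For distinct vertices $v_1,\dots,v_K$, put
\[
\Phi(v_1,\dots,v_K)=\max_{P}\ \min_{\substack{a\neq b\,\in P\\ c\neq d\,\notin P}}h\big(\log|\lambda(v_a,v_b,v_c,v_d)|\big),
\]
where $P$ ranges over the subsets of $\{1,\dots,K\}$ with $0.45K\leq\#P\leq0.55K$. Thus $\Phi$ tests whether the $K$ points form two conformally separated groups of nearly equal size.

Let $F(t,\ell)$ be the average of $\Phi$ over all $K$-tuples of distinct vertices. We define $f(t)=f_n(t)$ as the expectation of $F(t,\ell)$ over the lengths. It takes values in $[0,1]$ and is invariant under relabeling.

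Let $\overline\Gamma(t,\ell)$ be the average of $\Gamma\ind_{\{-1\leq u\leq0\}}$ over all choices of four distinct vertices in place of $1,2,3,4$. Theorem \ref{energy} and exchangeability give $\E[\overline\Gamma]\leq Cn^{-1/2}$.

The function $F$ is locally Lipschitz in $\ell$. By Lemma \ref{deriv}, $|\partial_eF|$ is almost everywhere bounded by $CK^4$ times the average of $|p_e|\ind_{\{-1\leq u\leq0\}}$ over four vertices. Jensen's inequality and Lemma \ref{trace} give
\begin{equation}\label{grad}
\sum_e\frac{|\partial_eF|^2}{W_e}\leq C\Delta\,\overline\Gamma ,
\end{equation}
where from now on constants may depend on $K$.

\subsection{The Dirichlet form}

Write $\E_t$ for the expectation over the lengths of a fixed triangulation $t$. For a flippable edge $e$, let $f_e(t)$ be the expectation of $F$ with $\ell_e$ set to $0$. By (C), this is well defined and $f_e(t)=f_e(t^e)$. Using the involution, we get
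\[
\mathcal{E}(f)\leq\frac{C}{n}\,\E\Big[\sum_{e\text{ flippable}}\big(f(T_n)-f_e(T_n)\big)^2\Big].
\]

Since $\ell_e$ is exponential of mean one, $|f(t)-f_e(t)|\leq\E_t|\partial_eF|$. We also have
\[
W_e\leq\log(2+L_v+L_{v'})+\log(1+1/\ell_e),
\]
so that $\E_t[W_e]\leq C\log\Delta(t)$. By Cauchy--Schwarz and \eqref{grad},
\[
\sum_{e\text{ flippable}}\big(f(t)-f_e(t)\big)^2\leq\sum_e\E_t[W_e]\ \E_t\Big[\frac{|\partial_eF|^2}{W_e}\Big]\leq C\Delta(t)\log\Delta(t)\ \E_t[\overline\Gamma].
\]
We use this bound when $\Delta(t)\leq A\log n$, and the trivial bound $3n$ otherwise. By \eqref{known},
\[
\mathcal{E}(f)\leq Cn^{-3/2}\log n\,\log\log n .
\]

\subsection{The variance}\label{sec:variance}

We first show that $F$ fluctuates, by applying Proposition \ref{tripod} twice. Choose $K$ large and then $\eta$ small, so that for large $n$ a uniform $K$-tuple has the following behavior with probability at least $0.9$, whenever the sets $V_i,V_*$ have the sizes given there.
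\begin{itemize}
\item For $\tau=(\frac12,\frac14,\frac14)$, it avoids $V_*$ and has between $0.45K$ and $0.55K$ points in $V_1$.
\item For $\tau=(\frac13,\frac13,\frac13)$, it avoids $V_*$ and has at least $0.32K$ points in each $V_i$.
\end{itemize}

In the first case, take $P=\{a:v_a\in V_1\}$. Then \eqref{teich} shows that $\Phi=1$.

In the second case we claim that $\Phi=0$. Suppose that some $P$ gives a positive minimum, and let $P_i=\{a:v_a\in V_i\}$. Since $\#P_i\leq0.36K$, both $P$ and its complement have elements outside $P_i$. If $P_i$ contained indices $a\in P$ and $c\notin P$, we could choose $b\in P$ and $d\notin P$, both outside $P_i$. Positivity of the minimum would give $|\lambda(v_a,v_b,v_c,v_d)|<1$. On the other hand, \eqref{teich} would give $|\lambda(v_a,v_c,v_b,v_d)|<1$. This is impossible, as the two numbers are inverse to each other. So each $P_i$ lies on one side of the partition. One side then has at least $0.64K$ elements, a contradiction.

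Consequently, for large $n$,
\begin{equation}\label{fluct}
\P(F\geq0.9)\geq c\qquad\text{and}\qquad\P(F\leq0.1)\geq c .
\end{equation}

It remains to check that these fluctuations come from the triangulation and not from the lengths. Let $\widetilde F=F\cdot h(L_*-\log^3n-1)$. This function equals $F$ when $L_*\leq\log^3n$, and vanishes when $L_*\geq\log^3n+1$.

Suppose that $\Delta(t)\leq A\log n$. Then the probability that $L_*\geq\log^3n$ decays faster than any power of $n$. The Poincar\'e inequality for independent exponential variables gives
\[
\Var_t\widetilde F\leq\sum_e\E_t\big[\ell_e|\partial_e\widetilde F|^2\big].
\]
Since $\ell_eW_e\leq CL_*$, inequality \eqref{grad} bounds the right-hand side by $C(\log n)^4\,\E_t[\overline\Gamma]+o(1)$, uniformly in $t$. The mean of this bound tends to $0$. Together with \eqref{known}, this shows that $F-f(T_n)\to0$ in probability.

By \eqref{fluct}, the events $\{f(T_n)\geq0.8\}$ and $\{f(T_n)\leq0.2\}$ both have probability bounded below. Hence $\Var f(T_n)\geq c$, and Theorem \ref{main} is proved.\qed

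\medskip
The KPZ relation suggests that Theorem \ref{energy} is sharp. Since the conformal structure and the area measure are expected to determine the limiting surface, we do not expect any slower observable.

\begin{open}\label{question}
Is the relaxation time of the flip dynamics equal to $n^{3/2+o(1)}$? Does the lower bound $(*)$ hold for quadrangulations?
\end{open}

\end{document}
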